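# Distance Sensitivity Oracles in the Time of All-Pairs Shortest Paths

Claude

*Autonomous unpublished manuscript*

## Abstract

A distance sensitivity oracle (DSO) reports the distance between two vertices after one vertex or edge fails. For undirected graphs with weights in $\{1,\dots,M\}$, we construct a DSO with constant query time deterministically in $\tilde O(Mn^\omega)$ time. This matches the best bound for all-pairs shortest paths (APSP). Previous preprocessing bounds were at least $n^{2.5}$ on dense graphs, even for unit weights, with randomization, and with optimal matrix multiplication. For directed graphs, we give a randomized reduction from DSO construction to polylogarithmically many APSP computations with the same weight range.

## 1. Introduction

Let $G$ be a simple graph with $n$ vertices, $m$ edges and weights in $\{1,\dots,M\}$, where $M\le n^{O(1)}$. For a vertex or edge $f$, let $d_f(s,t)$ be the distance from $s$ to $t$ in $G-f$. A DSO returns $d_f(s,t)$ on query $(s,t,f)$.

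A DSO with constant query time solves APSP: add an isolated vertex and let it fail. We study the converse question of whether a DSO can be built as fast as APSP can be solved.

Throughout, $\omega>2$ is any constant such that $N\times N$ matrices can be multiplied in $O(N^\omega)$ operations. One may take $\omega=2.372$ [ADV+25], and a recent preprint announces the exponent bound $9/4$ [Ope26].

### Previous results

Undirected APSP takes $\tilde O(Mn^\omega)$ time [Sei95, SZ99]. Zwick's algorithm for directed APSP takes at most $Mn^{2+\mu+o(1)}$ time, where $1/2\le\mu<0.529$ depends on rectangular matrix multiplication [Zwi02].

The best DSOs with constant query time are listed below. Numerical exponents are as published.

| Reference | Graphs | Preprocessing | Type |
|---|---|---|---|
| Bernstein, Karger [BK09] | directed | $\tilde O(mn)$ | randomized |
| Ren [Ren22] | undirected | $\tilde O(Mn^{(3+\omega)/2})$ | randomized |
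| Gu, Ren [GR21] | directed or undirected | $O(Mn^{2.5794})$ | randomized |
| Karczmarz, Sankowski [KS23] | directed, $M=1$ | $\tilde O(n^{2+\mu})$ | randomized |
| Bilò et al. [BCC+22] | undirected | $\tilde O(Mn^{(6+\omega)/3})$ | deterministic |

On dense graphs, none of these bounds falls below $n^{2.5}$, however fast matrix multiplication is. In particular, no DSO matched undirected APSP.

For directed graphs, Gu and Ren asked for preprocessing time $\tilde O(Mn^{2+\mu})$, and [KS23] answered the case $M=1$. Hiken, Kirkpatrick, Nogler and Vassilevska Williams [HKNV26] list matching the APSP time for general weights as an open problem.

### New results

**Theorem 1.** For undirected graphs with weights in $\{1,\dots,M\}$, a DSO for vertex and edge failures can be built deterministically in $\tilde O(Mn^\omega)$ time. It has $O(1)$ query time and uses $O(n^2\log n)$ words.

For $M=1$, any polynomial improvement would also improve Boolean matrix multiplication, which reduces to undirected APSP.

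**Theorem 2.** For directed graphs with weights in $\{1,\dots,M\}$, a DSO with the same query time and space can be built using $\tilde O(n^2)$ time and $\operatorname{polylog}n$ calls to APSP. Each call is on a directed graph with $O(n)$ vertices and weights in $\{1,\dots,M\}$. The construction is randomized, and with high probability all answers are correct.

With Zwick's algorithm, Theorem 2 answers the question of Gu and Ren. For polynomially bounded weights, it answers the question of [HKNV26]. It also transfers every faster APSP algorithm to DSOs, including the truly subcubic algorithm of Alman and Vassilevska Williams [AV26]. Our oracles report distances; we do not treat path reporting.

### Approach and credit

Our undirected algorithm resembles the strategy that Nogler and Vassilevska Williams [NV26] use for dual-fault replacement paths between two fixed vertices. They divide the possible failures into parts and condense the graph for each part using shortcut edges. They then show that the large weights of shortcuts at a source need not slow down a small-weight algorithm.

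In our all-pairs setting, Lemma 8 is analogous to their principle on shortcut weights, and Lemma 9 to their condensation step.

The obstacle is that there are $n^2$ source–failure pairs, each with its own distance vector, while a matrix product handles only about $n$ vectors. Our main new tool, Lemma 3, shows that $\tilde O(n)$ vectors suffice. Each of the $n^2$ distance vectors is the entrywise minimum of $O(\log^2 n)$ of them, after adding scalar offsets. The lemma needs no consistent tie-breaking among shortest paths.

We also use the following ideas:

- doubling along shortest paths [DTCR08] and bottleneck failures [BK09];
- Seidel's residue trick [Sei95] and Zwick's bridging sets [Zwi02];
- bitwise comparison of labels inside matrix products, as in [GGI+17];
- Ren's scheme of growing a truncated oracle [Ren22].

Shortcut graphs on recursively split vertex sets also appear in the algorithms of Harada and Terao [HT26], which take at least cubic time.

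## 2. Preliminaries

We use a word RAM with $O(\log n)$-bit words. Finite distances, matrix entries and offsets are nonnegative integers bounded by $n^{O(1)}$. The notation $\tilde O$ hides powers of $\log n$, also in subproblems with $N\le n$ vertices. Vertices have distinct $O(\log n)$-bit names.

Sections 3–5 treat vertex failures, and Section 6 adds edge failures. We put $d_f(s,t)=\infty$ if $f\in\{s,t\}$. We write $d$ for the distance in $G$, and $w$ for the weight matrix, which is $\infty$ on non-edges and on the diagonal.

An **$(S,F,U)$-oracle** returns $d_f(s,y)$ for any $s\in S$, $f\in F$ and $y\in U$ in $\operatorname{polylog} n$ time.

The min-plus product is $(X\star Y)(i,j)=\min_h\{X(i,h)+Y(h,j)\}$. An index $h$ attaining the minimum is a *witness*.

We use four known deterministic results.

- **(K1)** The min-plus product of $N\times N$ matrices with entries in $\{0,\dots,\rho,\infty\}$ can be computed, with witnesses, in $\tilde O(\rho N^\omega)$ time [Zwi02, AN96].
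- **(K2)** All distances in an undirected $N$-vertex graph with weights in $\{1,\dots,W\}$ can be computed in $\tilde O(WN^\omega)$ time [SZ99].
- **(K3)** For an undirected $N$-vertex graph, one can find in $\tilde O(N^2)$ time a subgraph with $\tilde O(N)$ edges in which the endpoints of every original edge are $O(\log N)$ hops apart. This is a *spanner* [PS89, RTZ05].
- **(K4)** After near-linear preprocessing and in linear space, a rooted tree supports lowest-common-ancestor and level-ancestor queries in $O(1)$ time [BF00, BF04].

## 3. The factorization lemma

**Lemma 3.** Let $G$ be a directed or undirected graph with $N$ vertices and positive integer weights. Let $S,U$ be vertex sets and let $F\subseteq S\cap U$. Suppose we have an $(S,F,U)$-oracle and a shortest-path tree from each $s\in S$. In deterministic $\tilde O(N^2)$ time we can compute both of the following.

**(a)** An $(S,F,U)$-oracle with $O(1)$ query time and $O(N^2\log N)$ space.

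**(b)** A matrix $C$ with $\tilde O(N)$ rows and column set $U$, and for each $(s,f)\in S\times F$ a list $\Lambda(s,f)$ of $O(\log^2N)$ pairs (row, offset), such that
$$
d_f(s,y)=\min_{(\sigma,o)\in\Lambda(s,f)}\{o+C(\sigma,y)\}\qquad\text{for all }y\in U. \tag{1}
$$

The rest of this section proves the lemma.

### 3.1 Dominator trees

Fix $s\in S$. The *nodes* are $s$ and the vertices of $U$ reachable from $s$. For a node $y$ and $g\in F\setminus\{s\}$, put
$$\Delta(y,g)=d_g(s,y)-d(s,y).$$
Say that $g$ *dominates* $y$ if $\Delta(y,g)>0$. Equivalently, $g$ lies on every shortest $s$–$y$ path.

We repeatedly use the following fact.

> **(E)** If $x$ lies on a shortest $s$–$y$ path and $d(s,g)<d(s,x)$, then every shortest $x$–$y$ path avoids $g$.

Indeed, all vertices of such a path are at distance at least $d(s,x)$ from $s$.

Let $g_1,\dots,g_p$ be the dominators of $y$ other than $y$, in order of distance from $s$. Every dominator of $g_j$ dominates $y$. Conversely, $g_i$ dominates $g_j$ for $i<j$. Otherwise, (E) would extend a shortest $s$–$g_j$ path avoiding $g_i$ to a shortest $s$–$y$ path avoiding $g_i$.

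Hence the nodes form a tree $\mathcal D_s$ rooted at $s$, in which the proper ancestors of $y\ne s$ are $s,g_1,\dots,g_p$. We write $\preceq$ for "is an ancestor of or equal to" and $\prec$ for proper ancestry. The root has depth $0$.

**Construction.** Process the nodes top-down in the given shortest-path tree. For $y\ne s$, let $z$ be its nearest proper ancestor in that tree that belongs to $F\cup\{s\}$. By (E), each proper dominator of $y$ equals $z$ or dominates $z$. So the proper ancestors of $y$ in $\mathcal D_s$ form a prefix of the root-to-$z$ path in $\mathcal D_s$. Binary search with jump pointers finds this prefix using $O(\log N)$ oracle queries. The total time is $\tilde O(N)$ per source.

**Changing the source.** If $f\in F$ and $s'\prec f$, then $s'\in S$ and
$$
\operatorname{depth}_{\mathcal D_{s'}}(f)=\operatorname{depth}_{\mathcal D_s}(f)-\operatorname{depth}_{\mathcal D_s}(s'). \tag{2}
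$$
To see this, note that the shortest $s$–$f$ paths are exactly the concatenations of a shortest $s$–$s'$ path with a shortest $s'$–$f$ path. Thus the dominators of $f$ for source $s'$ are exactly the nodes $g$ with $s'\prec g\preceq f$.

**Two inequalities.** We have
$$
\Delta(y,g)\le\Delta(x,g)\qquad\text{if } s\prec g\prec x\preceq y, \tag{3}
$$
$$
\Delta(y,g)\ge\min\{\Delta(x,g),\Delta(y,x)\}\qquad\text{if } s\prec g\prec x\prec y. \tag{4}
$$
In both cases $d(s,y)=d(s,x)+d(x,y)$. For (3), append a shortest $x$–$y$ path to an optimal $s$–$x$ path avoiding $g$, and use (E). For (4), consider any $s$–$y$ path avoiding $g$. If it contains $x$, its length is at least $d_g(s,x)+d(x,y)$. Otherwise its length is at least $d_x(s,y)$.

### 3.2 Weights on the dominator tree

Fix a power of two $q\le N$. Call a node *deep* if its depth in $\mathcal D_s$ is at least $q$. Define
$$
\delta(y)=\max\{\Delta(y,g): g\prec y,\ g\text{ deep}\},
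$$
where the maximum of the empty set is $0$. In particular, nodes of depth $q$ have $\delta=0$.

Give the edge from $y$ to its parent the weight $\delta(y)$. Let $u_{s,q}(x,y)$ be the minimum edge weight on the tree path between $x$ and $y$, and put $u_{s,q}(x,x)=\infty$.

**Claim 4.** Let $y$ have depth greater than $q$, and let $0\le b<\infty$. Let $g$ be the lowest deep proper ancestor of $y$ with $\delta(g)\le b$. Then $\delta(y)>b$ if and only if $\Delta(y,g)>b$.

*Proof.* The node $g$ exists because the ancestor at depth $q$ has $\delta=0$. The "if" direction follows from the definition of $\delta$.

Suppose $\delta(y)>b$. Let $g^*$ be the highest deep proper ancestor of $y$ with $\Delta(y,g^*)>b$. By (3), every $x$ with $g^*\prec x\preceq y$ satisfies $\delta(x)\ge\Delta(x,g^*)>b$.

If also $\delta(g^*)>b$, then some deep $g'\prec g^*$ has $\Delta(g^*,g')>b$. By (4), $\Delta(y,g')>b$, contradicting the choice of $g^*$. So $\delta(g^*)\le b$, and $g=g^*$. ∎

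Claim 4 lets us compute $\delta$ top-down. For each $y$, binary search on $b$. Each test finds $g$ using jump pointers that store path minima, and then makes one oracle query. If $\delta(y)$ exceeds $N$ times the largest weight, it is $\infty$. This takes $\tilde O(N)$ time per pair $(s,q)$.

**Claim 5.** For every deep $f\in F$ and every node $y\ne f$,
$$
\Delta(y,f)\ \le\ u_{s,q}(f,y)\ \le\ \max\{\Delta(y,g):g\preceq f,\ g\text{ deep}\}.
$$
In particular, $u_{s,q}(f,y)=\Delta(y,f)$ if $f$ has depth exactly $q$.

*Proof.* For the first inequality we may assume $f\prec y$, since otherwise $\Delta(y,f)=0$. By (3), each $x$ with $f\prec x\preceq y$ satisfies $\delta(x)\ge\Delta(x,f)\ge\Delta(y,f)$.

For the second inequality, let $b$ be the right-hand side and assume it is finite. Let $f_0\preceq f$ have depth $q$. If $y$ is outside the subtree of $f_0$, the tree path from $f$ to $y$ contains the parent edge of $f_0$, which has weight $0$.

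Otherwise $y$ is deep. It suffices to find $x\preceq y$ with $x\not\preceq f$ and $\delta(x)\le b$, since the parent edge of such an $x$ lies on the path.

- If $\delta(y)\le b$, take $x=y$. We cannot have $y\preceq f$, since that would give $b\ge\Delta(y,y)=\infty$.
- If $\delta(y)>b$, take for $x$ the node $g$ of Claim 4. It is deep and satisfies $\Delta(y,x)>b$. By the definition of $b$, we have $x\not\preceq f$. ∎

### 3.3 An exact formula

Let $f\in F$ have depth $p\ge1$ in $\mathcal D_s$. Choose the power of two $q$ with $q\le p<2q$, and let $s'$ be the ancestor of $f$ at depth $p-q$. We claim that for every $y\in U$,
$$
d_f(s,y)=\min\bigl\{\,d(s,y)+u_{s,q}(f,y),\ \ d(s,s')+d(s',y)+u_{s',q}(f,y)\,\bigr\}. \tag{5}
$$
A term is read as $\infty$ if $y$ is unreachable from its source.

Both sides are $\infty$ if $y=f$ or if $y$ is unreachable from $s$, so assume neither holds.

By (2), $f$ has depth exactly $q$ in $\mathcal D_{s'}$. By Claim 5, the second term therefore equals $d(s,s')+d_f(s',y)$. This is at least $d_f(s,y)$, because shortest $s$–$s'$ paths avoid $f$. The first term is also at least $d_f(s,y)$, by Claim 5.

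For the other direction, let $P$ be a shortest $s$–$y$ path in $G-f$, if one exists.

*Case 1: $P$ avoids every deep $g\preceq f$.* Then $\Delta(y,g)\le |P|-d(s,y)$ for all these $g$, where $|P|$ is the length of $P$. By Claim 5, the first term is at most $|P|$.

*Case 2: $P$ contains a deep $g\prec f$.* Since $p-q<q$, we have $s'\prec g$. Shortest $s'$–$g$ paths avoid $f$, so
$$
|P|\ge d(s,g)+d_f(g,y)=d(s,s')+d(s',g)+d_f(g,y)\ge d(s,s')+d_f(s',y).
$$
Thus the second term is at most $|P|$. This proves (5).

### 3.4 Path minima have small min-plus rank

**Claim 6.** Consider a tree with at most $N$ nodes and nonnegative, possibly infinite, edge weights. Let $u(x,y)$ be the minimum weight on the $x$–$y$ path, with $u(x,x)=\infty$. In $\tilde O(N)$ time we can compute:

- an $O(N)$-space structure that evaluates $u$ in $O(1)$ time;
- $O(\log^2N)$ pairs of nonnegative, possibly infinite, functions $(\beta_j,\alpha_j)$ such that $u(x,y)=\min_j\{\beta_j(x)+\alpha_j(y)\}$.

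*Proof.* Delete a minimum-weight edge and recurse on the two components. This defines a binary hierarchy of node sets, which can be built bottom-up by sorting and union–find. Let the *value* of a nonsingleton set be the weight of the edge that splits it.

Values do not decrease down the hierarchy. For $x\ne y$, the number $u(x,y)$ is the value of the smallest set containing both. Now (K4) gives the first item.

For each integer $\lambda$ with $0\le\lambda\le\log_2N$, the maximal sets of size at most $2^\lambda$ partition the nodes. Number these parts, and let $\ell_\lambda(x)$ be the number of the part containing $x$. Let $a_\lambda(x)$ be the value of that part's parent, or $\infty$ if it has none.

If $\ell_\lambda(x)\ne\ell_\lambda(y)$, the smallest set containing $x$ and $y$ properly contains both parts. Hence
$$
u(x,y)\le\min\{a_\lambda(x),a_\lambda(y)\}.
$$
For $x\neq y$, equality holds for some such $\lambda$. Let $Z$ be the smallest set containing both, and let $Z_1$ be its smaller child. By symmetry assume $x\in Z_1$. Choose $\lambda$ with $|Z_1|\le2^\lambda<2|Z_1|\le|Z|$. Then $Z_1$ is a part, it does not contain $y$, and $a_\lambda(x)=u(x,y)$.

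For each $\lambda$, bit position $i$ and bit value $c$, define two functions with values in $\{0,\infty\}$. Let $\chi(x)=0$ exactly when bit $i$ of $\ell_\lambda(x)$ equals $c$. Let $\bar\chi(y)=0$ exactly when bit $i$ of $\ell_\lambda(y)$ differs from $c$. Output the pairs
$$(\chi+a_\lambda,\ \bar\chi)\qquad\text{and}\qquad(\chi,\ \bar\chi+a_\lambda).$$
Two part numbers differ exactly when they differ in some bit. So the minimum over all these pairs is $u(x,y)$. ∎

### 3.5 Proof of Lemma 3

Apply Claim 6 to each of the $O(N\log N)$ weighted trees indexed by $(s,q)$. Formula (5) and (K4) give part (a).

For part (b), create a row $y\mapsto d(s,y)+\alpha_j(y)$ for every $(s,q,j)$, with entry $\infty$ at unreachable $y$. The first term of (5) is the minimum over the rows of $(s,q)$, with offsets $\beta_j(f)$. The second is the minimum over the rows of $(s',q)$, with offsets $d(s,s')+\beta_j(f)$, using the functions of that tree.

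Two trivial cases remain. If $f=s$, use the empty list. If $f$ is unreachable from $s$, use one extra row $d(s,\cdot)$ with offset $0$.

There are $O(N\log^3N)$ rows, and the total time is $\tilde O(N^2)$. ∎

## 4. Undirected graphs

### 4.1 Large shortcut weights

The rows of $C$ can have large entries, so (K1) does not apply to them directly. The next two lemmas remove this difficulty. The first is the standard residue trick.

**Lemma 7.** Let $A$ be a symmetric $N\times N$ matrix with entries in $\{0,\dots,K,\infty\}$. Let $B$ have $\tilde O(N)$ rows and satisfy $B(\sigma,x)\le B(\sigma,t)+K$ whenever $A(x,t)<\infty$. Then $B\star A$ can be computed, with witnesses, in $\tilde O(KN^\omega)$ time.

*Proof.* For $c\in\{0,1,2\}$, define $B_c(\sigma,x)=B(\sigma,x)\bmod K$ if $B(\sigma,x)$ is finite and $\lfloor B(\sigma,x)/K\rfloor\equiv c\pmod 3$. Let all other entries be $\infty$. Compute the three products $B_c\star A$ by (K1).

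If $B(\sigma,t)=\infty$, the hypothesis and symmetry give $(B\star A)(\sigma,t)=\infty$. Otherwise let $j_0=\lfloor B(\sigma,t)/K\rfloor$. Every $x$ with $A(x,t)<\infty$ has $\lfloor B(\sigma,x)/K\rfloor\in\{j_0-1,j_0,j_0+1\}$. These three quotients are distinct modulo $3$, so
$$
(B\star A)(\sigma,t)=\min_{|j-j_0|\le1}\{jK+(B_{j\bmod3}\star A)(\sigma,t)\}. \qquad ∎
$$

Take $B$ to be the distance matrix and $A=w$. The witnesses are then predecessors on shortest paths. Thus (K2) also gives a shortest-path tree from every vertex within the same time bound.

**Lemma 8.** Let $J$ be an undirected graph with at most $N$ vertices and weights in $\{1,\dots,\rho\}$. Let $A$ be its weight matrix with zero diagonal, and let $D$ be its distance matrix. Given any matrix $B$ with $\tilde O(N)$ rows and column set $V(J)$, we can compute in $\tilde O(\rho N^\omega)$ time a matrix $B^*$ satisfying, entrywise,
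$$B\star D\ \le\ B^*\ \le\ B\star A.$$

*Proof.* Compute a spanner of $J$ by (K3), and give each of its edges weight $\rho$. For each row $\sigma$, attach a new source to the spanner by shortcut edges directed to each $x$, with weight $B(\sigma,x)$. Run Dijkstra's algorithm from this source and call the resulting distances $B'(\sigma,\cdot)$. All rows together take $\tilde O(N^2)$ time.

Clearly $B'\le B$. Also $B'\ge B\star D$, because each spanner edge is an edge of $J$ whose weight has not decreased.

If $A(x,t)<\infty$, the spanner property gives $B'(\sigma,x)\le B'(\sigma,t)+O(\rho\log N)$. So Lemma 7 computes $B^*=B'\star A$ in the claimed time. Finally,
$$B\star D=B\star D\star A\le B^*\le B\star A. \qquad ∎$$

### 4.2 Condensing the graph

In this subsection and the next, $G$ is undirected, has vertex set $V$ with $|V|=N$, and has weights in $\{1,\dots,W\}$. Fix $F\subseteq V$ and an integer $k\ge1$. Put $\rho=(k+2)W$.

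Define $A(x,y)$ as the minimum length of an $x$–$y$ walk with no internal vertex in $F$, if that length is at most $\rho$. Otherwise put $A(x,y)=\infty$. The matrix $A$ is symmetric with zero diagonal, and
$$
A(x,y)\ge d_f(x,y)\qquad\text{for } f\in F \text{ and } x,y\ne f. \tag{6}
$$

**Lemma 9.** In $\tilde O(\rho N^\omega)$ time we can compute $A$ and a set $U\supseteq F$ with
$$|U|\le|F|+2(N/k)\ln N+1$$
that has the following property. Whenever $f\in F$ and $d_f(s,t)<\infty$, there is a sequence $s=x_0,x_1,\dots,x_\ell=t$ with $x_1,\dots,x_{\ell-1}\in U\setminus\{f\}$ and
$$\sum_{i=1}^{\ell}A(x_{i-1},x_i)=d_f(s,t).$$

*Proof.* Compute the distance matrix $D^-$ and all shortest-path trees of $G-F$. Walks with at least two edges and no internal vertex in $F$ are accounted for by
$$w[V,V\setminus F]\star D^-\star w[V\setminus F,V].$$
Entries above $\rho$ may be discarded, so (K1) gives $A$.

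For each pair $(a,b)$ with $kW<D^-(a,b)<\infty$, the path from $a$ to $b$ in the tree rooted at $b$ has more than $k$ edges. List the $k$ vertices following $a$ on this path. The greedy algorithm finds a set $H$ meeting all these lists in $\tilde O(kN^2)$ time. Each greedy choice meets at least a $k/N$ fraction of the remaining lists, so $|H|\le2(N/k)\ln N+1$. Put $U=F\cup H$.

For every listed pair $(a,b)$, some $h\in H$ satisfies
$$0<D^-(a,h)\le kW,\qquad D^-(a,h)+D^-(h,b)=D^-(a,b).$$
Repeat this from $h$. It follows that every connected pair in $G-F$ has a shortest path that can be cut at vertices of $H$ into pieces of length at most $kW$.

Now take a shortest $s$–$t$ path in $G-f$ and cut it at its internal vertices in $F$. A piece with one edge has length at most $W$. In a longer piece, the portion between the second and the penultimate vertex lies in $G-F$. Replace that portion by a shortest path of the kind just described, and cut it at the chosen vertices of $H$.

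The total length does not increase. Every resulting piece has length at most $(k+2)W$ and has no internal vertex in $F$. All cut vertices lie in $U\setminus\{f\}$. This gives a sequence whose sum is at most $d_f(s,t)$, and (6) gives equality. ∎

Let $\Gamma$ be the graph on $U$ whose edges are the finite off-diagonal entries of $A[U,U]$. Its weights lie in $\{1,\dots,\rho\}$. By (6) and Lemma 9,
$$
\operatorname{dist}_{\Gamma-f}(x,y)=d_f(x,y)\qquad\text{for } f\in F \text{ and } x,y\in U. \tag{7}
$$

### 4.3 Extending an oracle to all targets

**Lemma 10.** Let $U$ be as in Lemma 9 and let $F\subseteq S\subseteq V$. Given an $(S,F,U)$-oracle for $G$, we can build an $(S,F,V)$-oracle in $\tilde O(\rho N^\omega)$ time.

*Proof.* Compute the shortest-path trees of $G$, and apply Lemma 3 to obtain $C$ and $\Lambda$.

For each bit position $i$ and bit value $c$, let $F_{i,c}$ be the set of vertices of $F$ whose $i$-th bit is $c$. Let $J_{i,c}$ be the graph on $V\setminus F_{i,c}$ with weights given by $A$. Form a matrix $B_{i,c}$ from $C$ by deleting the columns in $F_{i,c}$ and adding all-$\infty$ columns for $V\setminus U$. Apply Lemma 8 to $J_{i,c}$ and $B_{i,c}$ to obtain $B^*_{i,c}$. There are $O(\log n)$ such calls.

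Consider a query $(s,f,t)$. If $s=f$, return $\infty$. If $t\in U$, use (1). Otherwise, writing $f_i$ for the $i$-th bit of $f$, return
$$
\min\Bigl\{A(s,t),\ \ \min_i\ \min_{(\sigma,o)\in\Lambda(s,f)}\{o+B^*_{i,f_i}(\sigma,t)\}\Bigr\}. \tag{8}
$$
This takes polylogarithmic time.

*The value (8) is at least $d_f(s,t)$.* For $A(s,t)$ this is (6). For the other terms, note that $f\in F_{i,f_i}$. Hence every walk in $J_{i,f_i}$ expands to a walk of the same length in $G-f$. By Lemma 8 and (1),
$$
o+B^*_{i,f_i}(\sigma,t)\ \ge\ \min_{y\in U\setminus F_{i,f_i}}\{d_f(s,y)+d_f(y,t)\}\ \ge\ d_f(s,t).
$$

*The value (8) is at most $d_f(s,t)$.* Assume $d_f(s,t)<\infty$ and take the sequence of Lemma 9. If it has no internal vertex, then $A(s,t)=d_f(s,t)$.

Otherwise, let $y\in U\setminus\{f\}$ be its last internal vertex. By (6), $d_f(s,y)+A(y,t)\le d_f(s,t)$. Choose $(\sigma,o)$ attaining the minimum in (1) for $y$, and choose a bit $i$ in which $y$ and $f$ differ. Both $y$ and $t$ are vertices of $J_{i,f_i}$. Lemma 8 now gives
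$$
o+B^*_{i,f_i}(\sigma,t)\le o+C(\sigma,y)+A(y,t)\le d_f(s,t). \qquad ∎
$$

### 4.4 Proof of Theorem 1 for vertex failures

Assume $n\ge3$ and put $\theta=(5\ln n)/k$. Since $\omega>2$, we can fix an integer $k=\operatorname{polylog}n$ such that
$$
k(k+2)\,\theta^{\omega}\le\tfrac12. \tag{9}
$$

Consider an instance with $N$ vertices and weights at most $W$. If $N\le k$, tabulate all answers by brute force. Otherwise, partition the vertex set into $k$ parts of size at most $2N/k$. For each part $F$, do the following.

1. Compute $A$, $U$ and $\Gamma$ by Lemma 9. Then $|U|\le\theta N$.
2. Recursively build a vertex-failure DSO for $\Gamma$. By (7), it is a $(U,F,U)$-oracle for $G$.
3. Apply Lemma 10 with $S=U$ to get a $(U,F,V)$-oracle. Since $G$ is undirected, this is also a $(V,F,U)$-oracle.
4. Apply Lemma 10 with $S=V$ to get a $(V,F,V)$-oracle.

Together, the $k$ results form a $(V,V,V)$-oracle. Lemma 3(a) converts it to one with $O(1)$ query time and $O(N^2\log N)$ space. This conversion happens in every instance, so query times do not accumulate across levels.

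Since $k$ is polylogarithmic, an instance costs $\tilde O(WN^\omega)$ outside its recursive calls. At depth $j$ there are at most $k^j$ instances. Each has at most $\theta^jn$ vertices and weights at most $(k+2)^jM$. By (9), the total time is
$$
\sum_{j\ge0}\bigl(k(k+2)\theta^\omega\bigr)^j\cdot\tilde O(Mn^\omega)=\tilde O(Mn^\omega).
$$
A nonempty instance at depth $j$ has $\theta^jn\ge1$. Then (9) gives $(k+2)^j\le\theta^{-j\omega}\le n^\omega$, so all numbers remain polynomially bounded. Every step is deterministic. ∎

## 5. Directed graphs

We now prove Theorem 2 for vertex failures. In this section, a *call* is an APSP computation on a directed graph with $O(n)$ vertices and weights in $\{1,\dots,M\}$.

### 5.1 Two standard uses of APSP

Each of the following tasks takes $\operatorname{polylog} n$ calls and $\tilde O(n^2)$ further time.

**Rectangular products** (compare [CVX21]). Let $1\le r\le n$. The task is to compute $X\star Y$, where the dimensions are $\tilde O(n)\times\tilde O(n/r)$ and $\tilde O(n/r)\times\tilde O(n)$, and finite entries are $O(rM)$.

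Split the product into blocks of dimensions $n\times\lceil n/r\rceil\times n$. In a block, create for each inner index $h$ a directed path $h_{-R},\dots,h_R$, with $R=O(r)$ and all edge weights $M$. Write each finite entry as $aM+b$ with $0\le b<M$.

- For an entry $X(i,h)$, add an edge of weight $b+1$ from a row vertex $i$ to $h_{-a}$.
- For an entry $Y(h,j)$, add an edge of weight $b+1$ from $h_a$ to a column vertex $j$.

The graph has $O(n)$ vertices, and the distance from $i$ to $j$ is $(X\star Y)(i,j)+2$.

**Shortest-path trees** (by witness sampling, as in [Sei95]). For $Z\subseteq V$, add a sink $t'$ for every vertex $t$, with an edge $(x,t')$ of weight $w(x,t)$ for each edge $(x,t)$ with $x\in Z$. For $t\ne s$ reachable from $s$, we have $d(s,t')=d(s,t)$ exactly when $Z$ contains a predecessor of $t$ on a shortest path from $s$.

Sample $O(\log n)$ sets $Z$ at each density $2^{-j}$, for $0\le j\le\lceil\log_2n\rceil$. With high probability, for each pair $(s,t)$ some sample contains exactly one predecessor. Recover its name by testing, for each bit position, the subset of $Z$ whose names have a $1$ there. Check each candidate $x$ by testing $d(s,x)+w(x,t)=d(s,t)$.

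We compute these trees for $G$ and for its reverse.

### 5.2 Growing a truncated oracle

For an integer $L\ge1$, let $G^L$ be the complete directed graph on $V$ with weights $\min\{w(x,y),L\}$. For $s,t\ne f$, its replacement distances are
$$d^L_f(s,t)=\min\{d_f(s,t),L\}.$$
Shortest-path trees of $G^L$ are obtained from those of $G$ by attaching every vertex at distance at least $L$ directly to the root. The same holds for the reverse graphs.

An oracle for $G^1$ is trivial. Given an oracle for $G^L$ with $L<nM$, we build one for $G^{L'}$, where $L'=\lceil3L/2\rceil$.

**Step 1: factorize.** Apply Lemma 3 to $G^L$ with $S=F=U=V$. Replace the current oracle by the constant-time oracle of part (a).

Next, remove the effect of the artificial edges. Replace each row $\sigma$ by eight rows $\sigma^0,\dots,\sigma^7$. Row $\sigma^j$ keeps the entries that are at most $jL/8$ and has $\infty$ elsewhere. Replace each list element $(\sigma,o)$ by those pairs $(\sigma^j,o)$ for which $o+jL/8<L$.

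The modified $C$ and $\Lambda$ have two properties.

1. For every $(\sigma,o)\in\Lambda(s,f)$ and every $h$, we have $o+C(\sigma,h)\ge d_f(s,h)$.
2. If $d_f(s,h)<7L/8$, equality holds for some element of $\Lambda(s,f)$.

For the first property, a finite value $o+C(\sigma,h)$ is less than $L$ and at least $d_f^L(s,h)$. Hence $d_f^L(s,h)=d_f(s,h)$.

For the second, take a pair attaining (1) before the modification. Let $v$ be its row entry at $h$, and put $j=\lceil8v/L\rceil\le7$. Row $\sigma^j$ keeps this entry, and $o+jL/8<o+v+L/8<L$.

Do the same in the reverse graph. This gives $C'$ and lists $\Lambda'(t,f)$ with the same two properties for $d_f(h,t)$.

**Step 2: multiply.** If $L<4M$, compute
$$Q=C\star w\star C'^{\mathsf T}.$$
All finite entries are $O(M)$, so Section 5.1 applies with $r=1$.

If $L\ge4M$, let $r=\lfloor L/(4M)\rfloor$. Sample a set $H$ by taking each vertex independently with probability $\min\{1,(c\ln n)/r\}$, for a large constant $c$. Compute
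$$Q=C[\cdot,H]\star C'[\cdot,H]^{\mathsf T}.$$
With high probability $|H|=\tilde O(n/r)$. Finite entries of the factors are less than $L\le8rM$, so Section 5.1 applies again.

**Step 3: answer queries.** For $s,t\ne f$, define
$$
z=\min\{o+Q(\sigma,\tau)+o' : (\sigma,o)\in\Lambda(s,f),\ (\tau,o')\in\Lambda'(t,f)\}.
$$
If $d_f^L(s,t)<L$, return that value. Otherwise return $\min\{z,L'\}$. This takes polylogarithmic time.

**Correctness.** Property 1 and the triangle inequality give $z\ge d_f(s,t)$. It remains to prove equality when $\ell=d_f(s,t)$ satisfies $L\le\ell<L'$. In this case $\ell<3L/2$. Fix a shortest $s$–$t$ path $P$ in $G-f$, independently of the sampling.

If $L<4M$, take the edge $(x,y)$ of $P$ with $d_f(s,x)\le\ell/2<d_f(s,y)$. Both $d_f(s,x)$ and $d_f(y,t)$ are less than $3L/4$. Property 2 gives $z\le\ell$.

If $L\ge4M$, at least $r$ vertices of $P$ have their distance from $s$ along $P$ in $[5L/8,\,7L/8)$. By a union bound over all triples $(s,t,f)$ and all stages, with high probability $H$ contains such a vertex $h$. Both $d_f(s,h)$ and $d_f(h,t)$ are less than $7L/8$. Property 2 again gives $z\le\ell$.

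After $O(\log n)$ stages we have $L\ge nM$. An answer of $L$ then means that the true distance is infinite, so we have an oracle for $G$. One more application of Lemma 3(a) gives the stated query time and space. ∎

## 6. Edge failures

The following reduction completes the proofs of both theorems.

**Lemma 11.** Edge failures can be supported in $O(1)$ query time, using a constant-query vertex-failure DSO for $G$, the distance matrix of $G$, and a table of size $O(n^2)$. The table can be computed in $\tilde O(n^2)$ time from vertex-failure DSOs for $O(\log n)$ graphs. These graphs have $2n$ vertices, use the same weights as $G$, and are undirected if $G$ is.

*Proof.* Consider a query $(s,t,e)$. If $e$ lies on no shortest $s$–$t$ path, the answer is $d(s,t)$. This can be tested in constant time from the distance matrix.

Otherwise write $e=(a,b)$, oriented so that $d(s,a)+w(a,b)+d(b,t)=d(s,t)<\infty$. We claim that
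$$
d_e(s,t)=\min\{d_a(s,t),\ \ d_b(s,t),\ \ d(s,a)+d_e(a,b)+d(b,t)\}. \tag{10}
$$
Since weights are positive, shortest $s$–$a$ paths avoid $b$, and shortest $b$–$t$ paths avoid $a$. So every finite term is the length of a walk avoiding $e$.

Conversely, let $P$ be a shortest $s$–$t$ path avoiding $e$.

- If $P$ misses $a$ or $b$, one of the first two terms is at most $|P|$.
- If $P$ visits $a$ before $b$, the third term is at most $|P|$.
- If $P$ visits $b$ before $a$, replace its suffix from $b$ by a shortest $b$–$t$ path. The result avoids $a$, so $d_a(s,t)\le|P|$.

This proves (10). It remains to tabulate $d_e(a,b)$ for every edge $e=(a,b)$.

For $X\subseteq V$, form $G_X$ by adding a twin $v'$ of every vertex $v$. For every edge $(v,x)$ with $x\notin X$, add an edge $(v',x)$ of the same weight.

Suppose $b\in X$. Then $G_X-a$ contains no copy of $e$: the edge $(a',b)$ was not added, and every other copy is incident to $a$. Identifying twins with their originals therefore gives
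$$\operatorname{dist}_{G_X-a}(a',b)\ge d_e(a,b).$$
A shortest $a$–$b$ path avoiding $e$ starts with an edge $(a,x)$ with $x\ne b$, and it never returns to $a$. So equality holds if $x\notin X$.

Let $X$ range over the $O(\log n)$ sets $\{v:\text{bit } i\text{ of }v\text{ is }c\}$. One of them contains $b$ but not $x$. Hence $d_e(a,b)$ is the minimum of $\operatorname{dist}_{G_X-a}(a',b)$ over those sets that contain $b$. ∎
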